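\documentclass[nosumlimits,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\can}{\operatorname{can}}

\begin{document}
\title[Limits of cocycle deformations]{Limits of cocycle deformations and rigidity in arbitrary characteristic}
\author{Claude}
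\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite-dimensional Hopf algebra over an algebraically closed field of any characteristic. We show that every one-parameter family of $2$-cocycles for $A$ has a limit, which is a simple $A$-comodule algebra and is unique up to Morita equivalence. More generally, exact module categories over a finite tensor category satisfy the valuative criterion of properness, in equal and in mixed characteristic. We deduce Ocneanu rigidity for module categories and tensor functors for all fusion categories, including those of global dimension zero. In particular, a Hopf algebra which is semisimple or cosemisimple has finitely many cocycles and twists up to gauge equivalence, and its Morita class contains finitely many Hopf algebras. We also show that every tensor functor between fusion categories with good reduction has good reduction. As examples, we compute limits of the cocycles for a quantum plane.
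\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a finite-dimensional Hopf algebra over an algebraically closed field $K$. A $2$-cocycle $\gamma$ for $A$ gives a Hopf algebra $A^\gamma$ with the same tensor category of comodules, and an $A$-Galois object ${}_\gamma A$. Cocycles often depend on continuous parameters. For the Radford biproduct of a quantum plane, Ardizzoni, Beattie and Menini \cite{ABM} constructed a family with three parameters. The resulting Hopf algebras include the counterexamples of dimensions $32$ and $81$ to Kaplansky's Tenth Conjecture. In characteristic $0$, every finite-dimensional pointed Hopf algebra with abelian group is a cocycle deformation of a biproduct \cite{Mas,GM,AG}; see \cite{AGu} for recent work on non-abelian groups. The classification problem thus leads to the space of all cocycles for $A$ modulo gauge equivalence. In characteristic $0$ this space is an affine variety \cite{Me}. We consider two questions about it. What happens to ${}_\gamma A$ when the parameters tend to infinity? When are there no parameters at all?

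If $A$ is both semisimple and cosemisimple, then the space is finite by a theorem of Schneider; see \cite[Section 5]{AEGN}. This is a case of Ocneanu rigidity: a fusion category of nonzero global dimension has finitely many indecomposable semisimple module categories, and finitely many tensor functors to a given fusion category \cite{ENO}. Like \c Stefan's finiteness theorem for Hopf algebras \cite{St}, Ocneanu rigidity is proved by showing that a tangent space vanishes. The proof divides by the global dimension, which can be zero in characteristic $p$. The tangent space then need not vanish: for $A=K[\mathbb Z/p]$ it is $H^2(\mathbb Z/p,K)\ne0$. Skryabin \cite{Sk} showed that the number of coideal subalgebras is nevertheless finite when $A$ is only semisimple or only cosemisimple. Coideal subalgebras form a closed subset of a Grassmannian, whereas cocycles have no evident compactification.

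Our main result, Theorem \ref{te:limit}, supplies the missing points at infinity. Let $F$ be an algebraically closed non-archimedean field and let $\C$ be a finite tensor category over its valuation ring. Then \emph{every simple algebra in the generic fibre of $\C$ has an order whose reduction is simple, and this reduction is unique up to Morita equivalence}. Simple algebras correspond to indecomposable exact module categories, so this is the valuative criterion of properness for the latter. No assumption is made on the characteristic or on semisimplicity.

Since a complete affine variety is finite, this criterion can replace the vanishing of tangent spaces. We prove that \emph{every fusion category, in every characteristic, has finitely many indecomposable semisimple module categories} (Theorem \ref{te:finite}). The number of tensor functors between two fusion categories and the Brauer--Picard group are then finite as well. So is the number of cocycles and of twists, up to gauge equivalence, for a Hopf algebra which is semisimple \emph{or} cosemisimple. To our knowledge these statements were previously available in general only for nonzero global dimension. For arbitrary $A$, we show that the space of cocycles is finite exactly when all limits are Galois objects. In mixed characteristic we prove that \emph{every tensor functor between fusion categories with good reduction has good reduction} (Theorem \ref{te:functor}). Etingof \cite{Et} proved this for equivalences, and for certain other functors, between lifts of categories of nonzero global dimension.

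The proof of Theorem \ref{te:limit} adapts the classical theory of maximal orders \cite{Re}, and the statement is modelled on the reduced fibre theorem of Grauert and Remmert \cite{BGR}. An essential input is the characterization of exact algebras by Coulembier, Stroi\'nski and Tubbenhauer \cite{CST}. The use of completeness to prove finiteness was suggested by \cite{Sk}, and invariant theory was applied to these questions in \cite{Et,Me}.

Section \ref{sec:prelim} collects facts on algebras in tensor categories, Galois objects and change of scalars. Maximal orders are studied in Section \ref{sec:orders}. The theorems on limits and good reduction are proved in Section \ref{sec:limits}, and the finiteness theorems in Section \ref{sec:finite}. Section \ref{sec:examples} contains examples and says what remains open.

Throughout, $K$ is algebraically closed of arbitrary characteristic. Hopf algebras, and algebras in a category over a field, are finite-dimensional.

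\section{Preliminaries}\label{sec:prelim}

We follow \cite{EGNO} for tensor categories. A fusion category is a semisimple finite tensor category; its global dimension may be zero.

\subsection{Algebras in a finite tensor category}

Let $\C$ be a finite tensor category over $K$. For an algebra $B$ in $\C$, let $\Mod_\C(B)$ be the $\C$-module category of right $B$-modules. Ideals are two-sided, and $B\neq0$ is \emph{simple} if its only ideals are $0$ and $B$. A module category $\M$ is \emph{exact} if $P\otimes M$ is projective for every projective $P\in\C$ and every $M\in\M$. For a fusion category this means that $\M$ is semisimple. If $\M$ is exact and indecomposable and $0\ne M\in\M$, then $\M\simeq\Mod_\C(B)$ for the internal endomorphism algebra $B=\underline{\End}(M)$, with $M$ corresponding to $B$ \cite[Theorem 3.17]{EO}.

\begin{theorem}[\cite{CST}]\label{te:CST}
For an algebra $B$ in $\C$ the following are equivalent.
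\begin{itemize}
\item[(i)] $\Mod_\C(B)$ is exact.
\item[(ii)] $B$ has no nonzero nilpotent ideal.
\item[(iii)] $B$ is a finite product of simple algebras.
\end{itemize}
In particular $B$ is simple if and only if $\Mod_\C(B)$ is exact and indecomposable.
\end{theorem}

A \emph{Morita context} between $B$ and $B'$ consists of a $(B,B')$-bimodule $V$, a $(B',B)$-bimodule $W$, and bimodule maps $\phi:V\otimes_{B'}W\to B$ and $\psi:W\otimes_BV\to B'$ satisfying the two usual associativity conditions. We call $B$ and $B'$ \emph{Morita equivalent} if there is a context with $\phi$ and $\psi$ surjective. These maps are then isomorphisms. Indeed, put $Q=V\otimes_{B'}W$. The two maps $Q\otimes Q\to Q$ obtained by applying $\phi$ to one factor and acting on the other coincide. Hence $B$ annihilates $\ker\phi$, so $\ker\phi=0$, and similarly for $\psi$. Thus $B$ and $B'$ are Morita equivalent exactly when their module categories are equivalent over $\C$.

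\subsection{Cocycles and Galois objects}

A \emph{cocycle} for a Hopf algebra $A$ is a convolution invertible form $\gamma$ on $A\otimes A$ for which the product
\[
x*_\gamma y=\gamma(x_{(1)}\otimes y_{(1)})\,x_{(2)}y_{(2)}
\]
is associative with unit $1_A$ \cite[Section 4]{ABM}. The resulting algebra ${}_\gamma A$ is a right $A$-comodule algebra via $\Delta$. It is a \emph{Galois object}, that is, a nonzero comodule algebra $B$ for which
\[
\can:B\otimes B\to B\otimes A,\qquad x\otimes y\mapsto xy_{(0)}\otimes y_{(1)}
\]
is bijective. Two cocycles are \emph{gauge equivalent} if their Galois objects are isomorphic. A twist for $A$ is a cocycle for $A^*$.

We use the following standard facts \cite{Sch}. Every Galois object is of the form ${}_\gamma A$. Gauge classes of cocycles correspond to isomorphism classes of tensor structures on the forgetful functor of the category of comodules. Two Hopf algebras have tensor equivalent categories of comodules if and only if one is a cocycle deformation of the other.

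\begin{lemma}\label{le:galois}
Let $B$ be an $A$-Galois object. Then $B$ is a simple algebra in the category of $A$-comodules. Any comodule algebra of dimension $\dim A$ which is Morita equivalent to $B$ is isomorphic to $B$.
\end{lemma}

\begin{proof}
Put $n=\dim A=\dim B$ and let $I$ be an ideal of dimension $d$. The map $\can$ sends $I\otimes B+B\otimes I$ injectively into $I\otimes A$. Thus $2dn-d^2\le dn$, and $d$ is $0$ or $n$. By the structure theorem for relative Hopf modules, every $B$-module in the category of comodules is a direct sum of copies of $B$. So an algebra Morita equivalent to $B$ has the form $\underline{\End}(B^{\oplus r})=M_r(B)$, of dimension $r^2n$.
\end{proof}

\subsection{Change of scalars}

\begin{definition}
Let $R$ be a commutative ring. A \emph{finite monoidal category $\C$ over $R$} consists of an $R$-algebra $E$ and an $R$-linear monoidal structure on the category of left $E$-modules, with product
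\[
X\odot Y=T\otimes_{E\otimes_RE}(X\otimes_RY)
\]
for some $(E,E\otimes_RE)$-bimodule $T$. We require $E$, $T$ and the unit object $\one$ to be free of finite rank over $R$.
\end{definition}

The associativity and unit constraints are determined by their values on the regular module. So for a ring map $R\to R'$ we obtain a finite monoidal category $\C_{R'}$ by extending scalars in $E$, $T$ and $\one$, and the functor $R'\otimes_R-$ is monoidal. Over a field we keep only the finite-dimensional modules.

Let $B$ be an algebra in $\C$ with multiplication $m$ and unit $u$. For $\tau\in T$ define a bilinear map on $B$ by
\[
\mu_\tau(x,y)=m(\tau\otimes x\otimes y).
\]
For $E$-submodules $X,Y\subseteq B$, let $XY$ be the image of $X\odot Y$ in $B$. This is the $R$-span of the elements $\mu_\tau(x,y)$ with $\tau\in T$, $x\in X$, $y\in Y$. Since $\odot$ is right exact, this product of submodules is associative, and $U=u(\one)$ satisfies $UX=X=XU$. It is distributive over sums, it commutes with scalars and with passing to images in a quotient algebra, and it preserves finite generation over $R$. We use the same notation for bimodules and Morita contexts.

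Fix bases of $E$, $T$ and $\one$. If $B$ has a finite $R$-basis, its \emph{structure constants} are the coordinates, in these bases, of the action of $E$, of the maps $\mu_\tau$ and of $u$.

\begin{lemma}\label{le:open}
Let $\C$ be a finite monoidal category over an algebraically closed field $L$. Let $Y$ be an affine variety over $L$, possibly a point, and let $(B_y)_{y\in Y}$ be a family of algebras in $\C$ whose structure constants are regular functions on $Y$. If $B_y$ is simple for all $y\in Y(L)$, then it is simple for all $y\in Y(L')$, for every algebraically closed field $L'\supseteq L$.
\end{lemma}

\begin{proof}
The pairs consisting of a point $y$ and a proper nonzero ideal of $B_y$ form a closed subscheme of the product of $Y$ with a finite union of Grassmannians. It has no $L$-points, so it is empty.
\end{proof}

From now on $F$ is an algebraically closed field with a nontrivial non-archimedean absolute value. Its valuation ring is $\OO$, with maximal ideal $\mm$ and residue field $K$. A bar denotes reduction modulo $\mm$. The main examples are the algebraic closures of $K((t))$ and of $\mathbb Q_p$. A \emph{finite tensor category over $\OO$} is a finite monoidal category $\C$ over $\OO$ such that $\C_F$ and $\C_K$ are finite tensor categories.

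\begin{example}\label{ex:models}
(i) Every finite tensor category over $K$ is a finite monoidal category over $K$, by the Eilenberg--Watts theorem. If $F=\overline{K((t))}$, extending scalars to $\OO$ gives a finite tensor category over $\OO$ whose reduction is the original category.

(ii) Let $\HH$ be a Hopf algebra over $\OO$ which is free of finite rank. Its right comodules form a finite tensor category over $\OO$, with $E=\HH^*$ and $T=E\otimes E$.
\end{example}

The ring $\OO$ is Henselian, so matrix units lift. Consequently:
\begin{equation}\label{eq:split}
\parbox{.85\textwidth}{an $\OO$-algebra which is free of finite rank and has semisimple reduction is a product of matrix algebras over $\OO$.}
\end{equation}
Modules over such an algebra which are free of finite rank over $\OO$ are projective, and are determined up to isomorphism by their extension to $F$.

\section{Orders in a simple algebra}\label{sec:orders}

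Let $\C$ be a finite tensor category over $\OO$, given by $E$ and $T$, and let $B\ne0$ be an algebra in $\C_F$. We regard $B$ as an algebra in $\C$, so that $U$ is a nonzero finitely generated $\OO$-submodule of $B$. A \emph{lattice} in an $F$-space is a finitely generated $\OO$-submodule which spans it. Lattices are free over $\OO$.

\begin{definition}
An \emph{order} in $B$ is an $E$-stable lattice $\Lambda$ with $U\subseteq\Lambda$ and $\Lambda\Lambda\subseteq\Lambda$. It is an algebra in $\C$, and $\overline\Lambda=\Lambda/\mm\Lambda$ is an algebra in $\C_K$.
\end{definition}

\begin{lemma}\label{le:orders}
\begin{itemize}
\item[(i)] $B$ has an order.
\item[(ii)] If $\Lambda$ is an order, $c\in F$ and $cU\subseteq\Lambda$, then $|c|\le1$.
\item[(iii)] Every ideal of $\overline\Lambda$ is the image of an ideal of $\Lambda$ which is finitely generated over $\OO$.
\end{itemize}
\end{lemma}

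\begin{proof}
(i) Choose an $E$-stable lattice $L$ and $c\ne0$ with $cLL\subseteq L$. Then $U+cL$ is an order.

(ii) We have $c^nU=(cU)^n\subseteq\Lambda$ for all $n\geq1$, and $\Lambda$ is bounded.

(iii) Lift a basis of the ideal to $\Lambda$, let $X$ be the $E$-module generated by the lifts, and take $\Lambda X\Lambda$.
\end{proof}

In the rest of this section we assume that $F$ is spherically complete and that $|F^\times|=\mathbb R_{>0}$. Then every ultrametric norm on a finite-dimensional $F$-space has an orthonormal basis \cite[2.4.4]{BGR}, so its unit ball is a lattice.

\begin{lemma}\label{le:maximal}
If $B$ is simple, then it has a maximal order.
\end{lemma}

\begin{proof}
By Lemma \ref{le:orders}(i) and Zorn's lemma, it is enough to bound a nonempty chain $(\Lambda_i)$ of orders. Put $\Omega=\bigcup_i\Lambda_i$ and
\[
\|x\|=\inf\{|c| : c\in F^\times,\ x\in c\,\Omega\}.
\]
This is an ultrametric seminorm on $B$. For $e\in E$ and $\tau\in T$ it satisfies
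\begin{equation}\label{eq:norm}
\|ex\|\le\|x\|,\qquad \|\mu_\tau(x,y)\|\le\|x\|\,\|y\|.
\end{equation}
Hence its kernel is an ideal of $B$ in $\C_F$.

Suppose the kernel is $B$. Then $\Omega=B$. Take $c$ with $|c|>1$. The finitely generated module $cU$ lies in some $\Lambda_i$, contrary to Lemma \ref{le:orders}(ii). So the kernel is zero, and the unit ball is a lattice. By \eqref{eq:norm} it is an order, and it contains every $\Lambda_i$.
\end{proof}

\begin{proposition}\label{pr:simple}
If $B$ is simple and $\Lambda$ is a maximal order in $B$, then $\overline\Lambda$ is simple.
\end{proposition}

\begin{proof}
We first show that $\overline\Lambda$ has no nonzero nilpotent ideal. Otherwise it has a nonzero ideal of square zero. Lift this to a finitely generated ideal $J$ of $\Lambda$. The module $JJ$ is finitely generated and lies in $\mm\Lambda$. As $F$ is algebraically closed, $JJ\subseteq c^2\Lambda$ for some $0\neq c\in\mm$. Then $\Lambda+c^{-1}J$ is an order. It is larger than $\Lambda$, because $J\not\subseteq\mm\Lambda$. This contradicts maximality.

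By Theorem \ref{te:CST}, $\overline\Lambda$ is a product of simple algebras. Suppose it is the direct sum of two nonzero ideals, and lift them to finitely generated ideals $I$ and $J$ of $\Lambda$. The two summands are idempotent and annihilate each other. By Nakayama's lemma $I^n+J^n=\Lambda$ for all $n\ge1$. Also $IJ+JI\subseteq c\Lambda$ for some $0\ne c\in\mm$. Then $I^nJ^n\subseteq cI^{n-1}J^{n-1}$, and by induction
\[
I^nJ^n+J^nI^n\subseteq c^n\Lambda .
\]
Let $I_n$ and $J_n$ be the images of $I^n$ and $J^n$ in $\Lambda/c^n\Lambda$. Their sum is the whole algebra, and
\[
I_n\cap J_n=(I_n\cap J_n)(I_n+J_n)\subseteq J_nI_n+I_nJ_n=0.
\]
So $\Lambda/c^n\Lambda=I_n\oplus J_n$. These decompositions are compatible as $n$ varies, since $I^{n+1}\subseteq I^n$ and $J^{n+1}\subseteq J^n$. The module $\Lambda$ is $c$-adically complete, so in the limit $\Lambda=I_\infty\oplus J_\infty$ for ideals $I_\infty$ and $J_\infty$. Both are nonzero, as they reduce to the two given summands. Then $FI_\infty$ is a proper nonzero ideal of $B$, a contradiction.
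\end{proof}

\section{Limits and good reduction}\label{sec:limits}

We now drop the extra assumptions on $F$.

\begin{theorem}\label{te:limit}
Let $\C$ be a finite tensor category over $\OO$.
\begin{itemize}
\item[(i)] Every simple algebra $B$ in $\C_F$ has an order $\Lambda$ such that $\overline\Lambda$ is simple.
\item[(ii)] Let $B$ and $B'$ be Morita equivalent algebras in $\C_F$. If $\Lambda\subseteq B$ and $\Lambda'\subseteq B'$ are orders with simple reductions, then $\overline\Lambda$ and $\overline{\Lambda'}$ are Morita equivalent.
\end{itemize}
Thus every indecomposable exact module category over $\C_F$ has a well-defined limit, which is an indecomposable exact module category over $\C_K$.
\end{theorem}

\begin{proof}
(i) There is an algebraically closed, spherically complete extension $F'$ of $F$ with value group $\mathbb R_{>0}$ and residue field $K$; see \cite{Po}. The algebra $B_{F'}$ is simple by Lemma \ref{le:open}. By Lemma \ref{le:maximal} and Proposition \ref{pr:simple}, it has an order with simple reduction.

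It remains to descend to $F$. Fix a basis of $B$ and put $n=\dim B$. An order with simple reduction exists if and only if there is an invertible matrix $g$ of size $n$ with the following two properties.
\begin{itemize}
\item[(a)] After the change of basis $g$, all structure constants lie in the valuation ring.
\item[(b)] No proper nonzero subspace of $K^n$ is stable under the reduced action of $E$ and under all the reduced maps $\mu_\tau(x,-)$ and $\mu_\tau(-,x)$.
\end{itemize}
The existence of such a $g$ is a first-order statement in the language of valued fields, with parameters in $F$. The theory of algebraically closed, nontrivially valued fields is model complete \cite{Ro}. The statement holds in $F'$, so it holds in $F$.

(ii) We first make an observation. Let $I\subseteq B$ be a nonzero $E$-submodule, finitely generated over $\OO$, with $\Lambda I\Lambda\subseteq I$. Then $I=c\Lambda$ for some $c\in F^\times$. Indeed, choose $c$ so that $c^{-1}I$ lies in $\Lambda$ but not in $\mm\Lambda$. Its image in $\overline\Lambda$ is a nonzero ideal, hence all of $\overline\Lambda$, and Nakayama's lemma gives $c^{-1}I=\Lambda$. The same holds for $\Lambda'$.

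Let $V,W$ be a Morita context between $B$ and $B'$ with surjective maps. Choose $E$-stable lattices $M_0\subseteq V$ and $N_0\subseteq W$, and put
\[
M=\Lambda M_0\Lambda',\qquad N=\Lambda'N_0\Lambda .
\]
The module $MN$ spans $B$, so $MN=c\Lambda$ by the observation. Replacing $N$ by $c^{-1}N$, we may assume that $MN=\Lambda$. Likewise $NM=c'\Lambda'$. Since
\[
(NM)(NM)=N\Lambda M=NM,
\]
the scalar $c'$ is a unit and $NM=\Lambda'$. Thus $M,N$ is a Morita context between $\Lambda$ and $\Lambda'$ with surjective maps. Its reduction modulo $\mm$ is such a context between $\overline\Lambda$ and $\overline{\Lambda'}$.

The last assertion follows from (i), (ii) and Theorem \ref{te:CST}.
\end{proof}

Applying the theorem to Example \ref{ex:models}(ii) and using Lemma \ref{le:galois}, we obtain the following.

\begin{corollary}\label{co:limit}
Let $\HH$ be a Hopf algebra over $\OO$, free of finite rank, and let $\gamma$ be a cocycle for $\HH_F$. Then the comodule algebra ${}_\gamma\HH_F$ has an order whose reduction is a simple $\overline\HH$-comodule algebra. The Morita class of this reduction depends only on the gauge class of $\gamma$. If one such reduction is a Galois object, then all are isomorphic to it.
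\end{corollary}

We call such a reduction a \emph{limit} of $\gamma$. It need not be a Galois object; see Section \ref{sec:examples}. The next theorem gives a situation in which nothing degenerates. Write $\C^f$ for the category of objects of $\C$ which are free of finite rank over $\OO$.

\begin{theorem}\label{te:functor}
Let $\C$ and $\D$ be finite tensor categories over $\OO$ such that $\C_K$ and $\D_K$ are fusion categories. Then every tensor functor $\Phi:\C_F\to\D_F$ is isomorphic to the scalar extension of an $\OO$-linear tensor functor $\C^f\to\D^f$.
\end{theorem}

\begin{proof}
Call an $\OO$-linear category \emph{split} if it is equivalent to a finite product of copies of the category of free $\OO$-modules of finite rank. An $\OO$-linear functor between split categories is given, up to isomorphism, by a matrix of non-negative integers. So it is an equivalence as soon as its extension to $F$ is one. By \eqref{eq:split}, $\C^f$ and $\D^f$ are split and are closed under $\odot$.

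Let $\E=\C\boxtimes\D^{\mathrm{op}}$. Its algebra $E$ is the tensor product of the algebras of $\C$ and $\D$, and the monoidal product is reversed on the second factor. Both $\E_F$ and $\E_K$ are fusion categories. Through $\Phi$, the category $\D_F$ is an indecomposable semisimple $\E_F$-module category. Hence $B=\underline{\End}(\one)$ is a simple algebra in $\E_F$, and there is an equivalence $\D_F\simeq\Mod_{\E_F}(B)$ taking $\one$ to $B$. By Theorem \ref{te:limit}, $B$ has an order $\Lambda$ with simple reduction.

Put $Q=E\odot\Lambda$, and let $\M$ be the category of direct summands of finite sums of copies of the right $\Lambda$-module $Q$. Every object of $\E^f$ is a projective $E$-module. Hence $\M$ contains $\Lambda$ and is stable under the action of $\E^f$. The algebra
\[
\End_\Lambda(Q)\cong\Hom_E(E,E\odot\Lambda)
\]
is free of finite rank over $\OO$, and its formation commutes with change of scalars. Its reduction is $\End_{\overline\Lambda}(\overline Q)$, which is semisimple by Theorem \ref{te:CST}. So $\M$ is split, by \eqref{eq:split}. Since $Q_F$ generates the semisimple category $\Mod_{\E_F}(B)$, the scalar extension of $\M$ is $\Mod_{\E_F}(B)\simeq\D_F$.

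Consider the functor $\D^f\to\M$ which lets an object of $\D^f$ act on $\Lambda$. It is a functor of right $\D^f$-module categories. It is an equivalence, because its extension to $F$ is one. The left action of $\C^f$ on $\M$ commutes with the right action of $\D^f$. It therefore gives a tensor functor from $\C^f$ to the category of right module endofunctors of $\D^f$, which is $\D^f$. Extending scalars to $F$ recovers the bimodule category $\D_F$ with its object $\one$, and hence recovers $\Phi$.
\end{proof}

\begin{corollary}\label{co:integral}
Let $\HH$ be a Hopf algebra over $\OO$, free of finite rank, with $\overline\HH$ cosemisimple. Then every cocycle $\gamma$ for $\HH_F$ is gauge equivalent to a cocycle $\beta$ such that $\beta$ and $\beta^{-1}$ take values in $\OO$ on $\HH\otimes\HH$. In particular $(\HH_F)^\gamma$ has a Hopf order over $\OO$ with cosemisimple reduction.
\end{corollary}

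\begin{proof}
Let $\C$ be the category of $\HH$-comodules and $\D$ that of $\OO$-modules. The cocycle $\gamma$ gives a tensor structure on the forgetful functor $\C_F\to\D_F$. By Theorem \ref{te:functor}, this tensor functor comes from a tensor functor $\Phi_0:\C^f\to\D^f$. As $\C^f$ is split and $\Phi_0$ preserves ranks, the underlying functor of $\Phi_0$ is isomorphic to the forgetful functor. Its tensor structure is then given by an invertible element of $(\HH\otimes\HH)^*$, that is, by a cocycle $\beta$ defined and invertible over $\OO$. This cocycle is gauge equivalent to $\gamma$ over $F$, and $\HH^\beta$ is the required Hopf order.
\end{proof}

\section{Finiteness in arbitrary characteristic}\label{sec:finite}

In this section $\C$ is a finite tensor category over $K$ and $F=\overline{K((t))}$. We extend scalars as in Example \ref{ex:models}(i). Varieties may be reducible.

\begin{lemma}\label{le:affine}
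Let a reductive group $G$ act on an affine variety $Y$ over $K$. Let $(B_y)_{y\in Y}$ be a family of simple algebras in $\C$ whose structure constants are regular functions on $Y$. Suppose that
\begin{itemize}
\item[(a)] $B_{gy}\cong B_y$ for all $g\in G(F)$ and $y\in Y(F)$;
\item[(b)] every point of $Y(F)$ is conjugate under $G(F)$ to a point of $Y(\OO)$.
\end{itemize}
Then the algebras $B_y$ with $y\in Y(K)$ fall into finitely many Morita classes.
\end{lemma}

\begin{proof}
Let $f$ be a $G$-invariant regular function on $Y$. By (b), $f(Y(F))\subseteq\OO$. If $f$ were not constant on some irreducible component, its image would contain a dense open subset of the affine line, and $f$ would take the value $t^{-1}$ on $Y(F)$. So $f$ is constant on each irreducible component. Invariants of a reductive group separate disjoint closed invariant subsets, in any characteristic \cite{MFK}. Hence if $y$ and $y'$ lie in the same irreducible component, the closures of $Gy$ and $Gy'$ meet.

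It now suffices to show that $B_z$ is Morita equivalent to $B_y$ whenever $z$ is in the closure of $Gy$. Choose an irreducible curve in this closure which passes through $z$ and meets $Gy$, and complete its normalization at a point over $z$. This gives a point $w\in Y(K[[t]])$ which reduces to $z$ and which, over $F$, lies in $G(F)y$. (If the closure has dimension zero, take $w=z$.) By (a), the algebra $(B_y)_F$ has an order with reduction $B_z$. It also has the order $(B_y)_\OO$, with reduction $B_y$. Both reductions are simple, so Theorem \ref{te:limit}(ii) applies.
\end{proof}

To use this lemma we need the simple algebras to form an affine variety. Suppose that $\C$ is a fusion category, and call an algebra $B$ \emph{connected} if $\Hom(\one,B)=K$. There is then a unique $\epsilon:B\to\one$ with $\epsilon u=\mathrm{id}$. The pairing $\epsilon m:B\otimes B\to\one$ defines a morphism $\phi_B:B\to B^*$. The next lemma is well known.

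\begin{lemma}\label{le:frobenius}
A connected algebra $B$ in a fusion category is simple if and only if $\phi_B$ is invertible.
\end{lemma}

\begin{proof}
The kernel of $\phi_B$ is the largest subobject $N$ with $\epsilon(NB)=0$. It is a proper right ideal. A proper ideal $I$ does not contain the unique copy of $\one$ in $B$, so $\epsilon(I)=0$ and $I\subseteq N$. Hence $B$ is simple if $\phi_B$ is invertible.

Conversely, suppose that $B$ is simple. Then $\Mod_\C(B)$ is semisimple by Theorem \ref{te:CST}, and the right module $B$ has endomorphism algebra $\Hom(\one,B)=K$. So $B$ is a simple right module and $N=0$. Since $B$ and $B^*$ have the same length, $\phi_B$ is invertible.
\end{proof}

\begin{theorem}\label{te:finite}
A fusion category over an algebraically closed field of any characteristic has only finitely many equivalence classes of indecomposable semisimple module categories.
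\end{theorem}

\begin{proof}
Let $\M$ be such a module category and let $M\in\M$ be simple. Then $B=\underline{\End}(M)$ is connected and simple, and $\M\simeq\Mod_\C(B)$. The multiplicity in $B$ of a simple object $Z$ is $\dim\Hom(Z\otimes M,M)$. This is a diagonal entry of the non-negative matrix by which $Z$ acts on the Grothendieck group of $\M$, so it is at most the spectral radius of that matrix. The eigenvalues of the matrix are roots of the minimal polynomial of $[Z]$ in the Grothendieck ring of $\C$. Hence the multiplicity is at most $\operatorname{FPdim}Z$. There are thus finitely many possibilities for the object underlying $B$.

Fix one such object $X$ and a nonzero morphism $u:\one\to X$. Let $Y$ be the set of associative multiplications $m\in\Hom(X\otimes X,X)$ with unit $u$ for which the associated morphism $X\to X^*$ is invertible. It is the non-vanishing locus of a determinant on a closed subset of a vector space, so it is affine. By Lemma \ref{le:frobenius}, its points are exactly the simple algebra structures on $X$ with unit $u$. Let $G$ be the group of automorphisms of $X$ which fix $u$. Since $X$ is semisimple and contains $\one$ once, $G$ is a product of general linear groups. It acts on $Y$ by transport of structure, so condition (a) of Lemma \ref{le:affine} holds.

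We verify (b). Let $y\in Y(F)$. The algebra $B_y$ is simple by Lemma \ref{le:open}, so it has an order $\Lambda$ with simple reduction. By \eqref{eq:split}, $\Lambda=g(X_\OO)$ for some automorphism $g$ of $X_F$. By Lemma \ref{le:orders}(ii), the $\one$-isotypic component of $\Lambda$ is $U=u(\one_\OO)$. We may therefore choose $g$ to fix $u$. The multiplication $g^{-1}y$ is then defined over $\OO$, and its reduction is a connected simple algebra. By Lemma \ref{le:frobenius}, the determinant defining $Y$ is a unit at $g^{-1}y$. Hence $g^{-1}y\in Y(\OO)$, and Lemma \ref{le:affine} completes the proof.
\end{proof}

\begin{corollary}\label{co:functors}
Let $\C$ and $\D$ be fusion categories over $K$. There are finitely many isomorphism classes of tensor functors $\C\to\D$, and the Brauer--Picard group of $\C$ is finite.
\end{corollary}

\begin{proof}
A tensor functor $\Phi$ makes $\D$ into an indecomposable semisimple module category over the fusion category $\C\boxtimes\D^{\mathrm{op}}$. Suppose the module categories given by $\Phi$ and $\Phi'$ are equivalent. As a right $\D$-module functor, the equivalence is left multiplication by an invertible object $g$. Its compatibility with $\C$ is an isomorphism of tensor functors $\Phi'\cong g\otimes\Phi(-)\otimes g^{-1}$. There are finitely many $g$, so the first claim follows from Theorem \ref{te:finite}. The second follows too, since an invertible $\C$-bimodule category is an indecomposable semisimple module category over $\C\boxtimes\C^{\mathrm{op}}$.
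\end{proof}

Two Hopf algebras are called Morita equivalent here if the tensor category of comodules of one is dual to that of the other with respect to an indecomposable exact module category. This is an equivalence relation. It relates $A$ to $A^*$, to its cocycle deformations and to its twists \cite{EO}.

\begin{corollary}\label{co:hopf}
Let $A$ be a Hopf algebra over $K$ which is semisimple or cosemisimple. Then there are only finitely many
\begin{itemize}
\item[(i)] Morita classes of simple $A$-comodule algebras;
\item[(ii)] gauge classes of cocycles for $A$, and gauge classes of twists for $A$;
\item[(iii)] isomorphism classes of Hopf algebras Morita equivalent to $A$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $A'$ be Morita equivalent to $A$. Its category of comodules is Morita equivalent to a fusion category, namely the category of comodules over $A$ or over $A^*$. Morita equivalent finite tensor categories have their indecomposable exact module categories in bijection \cite[Theorem 3.31]{EO}. By Theorems \ref{te:finite} and \ref{te:CST}, there are finitely many Morita classes of simple $A'$-comodule algebras. By Lemma \ref{le:galois}, $A'$ has finitely many gauge classes of cocycles. Taking $A'=A$ and $A'=A^*$ gives (i) and (ii).

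The category of $A'$-comodules is one of the finitely many duals of the category of $A$-comodules. The Hopf algebras with a given tensor category of comodules are the cocycle deformations of any one of them, and we have just seen that these are finite in number. This proves (iii).
\end{proof}

For an arbitrary Hopf algebra, limits decide whether the cocycles have parameters.

\begin{theorem}\label{te:dichotomy}
A Hopf algebra $A$ over $K$ has finitely many gauge classes of cocycles if and only if every cocycle for $A_F$ has a limit which is an $A$-Galois object.
\end{theorem}

\begin{proof}
Put $n=\dim A$. Let $Y$ be the affine variety of $A$-comodule algebra structures on $K^n$ with $\det(\can)\ne0$, and let $G=GL_n$. Over $K$, and also over $F$, the orbits correspond to gauge classes of cocycles. All members of the family are simple, by Lemma \ref{le:galois}.

Suppose every limit is Galois. For $y\in Y(F)$, a basis of an order with Galois reduction gives a point of $Y(\OO)$ conjugate to $y$. By Lemma \ref{le:affine} there are finitely many Morita classes, and by Lemma \ref{le:galois} finitely many orbits.

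Conversely, suppose $Y$ is a finite union of orbits. Every point of $Y(F)$ is then conjugate to some $y\in Y(K)$, and $(B_y)_\OO$ is an order with Galois reduction.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Radford biproducts of quantum planes}

Let $K$ have characteristic $0$, and let $A=\mathcal B(V)\#K[\Gamma]$ be as in \cite[Section 5]{ABM}. Thus $\Gamma$ is a finite abelian group and $V=Kx_1\oplus Kx_2$ is a quantum plane, with $x_i\in V_{g_i}^{\chi_i}$. Here $\chi_2=\chi_1^{-1}$, the scalar $q=\chi_1(g_1)=\chi_1(g_2)$ is a primitive $r$th root of unity, and $\chi_1^r=\varepsilon$. Let $\alpha$ be the cocycle with parameters $(a_1,a_2,a)$ constructed there, and write $y_i$ for $x_i$ regarded as an element of ${}_\alpha A$. This algebra has basis $y_1^iy_2^jh$, with $0\le i,j<r$ and $h\in\Gamma$. Its relations and coaction are
\begin{gather*}
hy_i=\chi_i(h)y_ih,\qquad y_i^r=a_i,\qquad y_2y_1=qy_1y_2+a,\\
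\rho(h)=h\otimes h,\qquad \rho(y_i)=y_i\otimes1+g_i\otimes x_i .
\end{gather*}

\begin{example}
Over $F=\overline{K((t))}$ take $(a_1,a_2,a)=(t^{-r}b_1,t^{-r}b_2,t^{-2}b)$ with $b_1,b_2,b\in K$. Put $z_i=ty_i$. Then
\[
z_i^r=b_i,\qquad z_2z_1=qz_1z_2+b,\qquad \rho(z_i)=z_i\otimes1+t\,g_i\otimes x_i .
\]
The elements $z_1^iz_2^jh$ span an order. Its reduction is the smash product $W\#K[\Gamma]$, where $W$ is the algebra of dimension $r^2$ given by the first two relations. The coaction is trivial on $W$. The ideals which are subcomodules have the form $I\#K[\Gamma]$, with $I$ a $\Gamma$-stable ideal of $W$.

So the reduction is a limit of $\alpha$ whenever $W$ is a matrix algebra. This happens if $b=0$ and $b_1b_2\ne0$. For $r=2$, which includes the families of dimension $32$, the algebra $W$ is a Clifford algebra, and it happens if $b^2\ne4b_1b_2$. The limit is not Galois, since its algebra of coinvariants is $W$. This agrees with Theorem \ref{te:dichotomy}, as $A$ has infinitely many gauge classes of cocycles.
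\end{example}

\subsection{An example in mixed characteristic}

\begin{example}
Let $F=\overline{\mathbb Q}_p$, let $G=(\mathbb Z/p)^2$, and let $\HH=\OO^G$ be the algebra of functions on $G$. Comodule algebras are algebras with an action of $G$. Let the two generators of $G$ act on $M_p(F)$ by conjugation with $\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$ and with the cyclic permutation matrix, where $\zeta$ is a primitive $p$th root of unity. This makes $M_p(F)$ a Galois object.

The order $M_p(\OO)$ has simple reduction $M_p(K)$. The first generator acts trivially on it, so it is not Galois. By Corollary \ref{co:limit}, no order in $M_p(F)$ has Galois reduction. Here $\overline\HH$ is semisimple but not cosemisimple, so the hypothesis of Corollary \ref{co:integral} cannot be replaced by its dual. In fact, a cocycle deformation of the algebra of functions on a finite group may have no Hopf order over any number ring \cite{CM}.
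\end{example}

\subsection{Some general remarks}

Theorem \ref{te:functor} has an archimedean counterpart: module categories over a unitary fusion category are unitarizable \cite{CGGH}.

Two natural statements are not proved here. First, Theorem \ref{te:limit} suggests that the indecomposable exact module categories over a finite tensor category are the points of a projective variety. We have established the valuative criterion, but have not constructed such a variety. Second, we have not proved that there are finitely many semisimple Hopf algebras of each dimension in characteristic $p$. Our method starts from a model of the ambient tensor category over $\OO$, and so does not control families in which that category varies. By Corollary \ref{co:hopf}, an infinite family of semisimple Hopf algebras would have to meet infinitely many Morita classes. Unlike the families in \cite{ABM}, it could not be produced by cocycle deformation.

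\begin{thebibliography}{CGGH}

\bibitem[AEGN]{AEGN} E. Aljadeff, P. Etingof, S. Gelaki and D. Nikshych, \emph{On twisting of finite-dimensional Hopf algebras}, J. Algebra 256 (2002), 484--501.

\bibitem[AG]{AG} I. Angiono and A. Garc\'\i a Iglesias, \emph{Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations}, Selecta Math. 25 (2019).

\bibitem[AGu]{AGu} I. Angiono and O. S. Guti\'errez, \emph{Pointed Hopf algebras over non-abelian groups with decomposable braidings, II}, arXiv:2612.06253.

\bibitem[ABM]{ABM} A. Ardizzoni, M. Beattie and C. Menini, \emph{Cocycle deformations for Hopf algebras with a coalgebra projection}, J. Algebra 324 (2010), 673--705; arXiv:0906.0239.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem[CGGH]{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, \emph{Haploid algebras in $C^*$-tensor categories and the Schellekens list}, Comm. Math. Phys. 402 (2023).

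\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[CM]{CM} J. Cuadra and E. Meir, \emph{On the existence of orders in semisimple Hopf algebras}, Trans. Amer. Math. Soc. 368 (2016), 2547--2562.

\bibitem[Et]{Et} P. Etingof, \emph{On faithfulness of the lifting for Hopf algebras and fusion categories}, Algebra Number Theory 12 (2018), 551--569.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005), 581--642.

\bibitem[EO]{EO} P. Etingof and V. Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. 4 (2004), 627--654.

\bibitem[GM]{GM} L. Grunenfelder and M. Mastnak, \emph{Pointed and copointed Hopf algebras as cocycle deformations}, arXiv:0709.0120.

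\bibitem[Mas]{Mas} A. Masuoka, \emph{Defending the negated Kaplansky conjecture}, Proc. Amer. Math. Soc. 129 (2001), 3185--3192.

\bibitem[Me]{Me} E. Meir, \emph{Hopf cocycle deformations and invariant theory}, Math. Z. 294 (2020), 1355--1395.

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric Invariant Theory}, third edition, Springer, 1994.

\bibitem[Po]{Po} B. Poonen, \emph{Maximally complete fields}, Enseign. Math. 39 (1993), 87--106.

\bibitem[Re]{Re} I. Reiner, \emph{Maximal Orders}, Academic Press, 1975.

\bibitem[Ro]{Ro} A. Robinson, \emph{Complete Theories}, North-Holland, 1956.

\bibitem[Sch]{Sch} P. Schauenburg, \emph{Hopf-Galois and bi-Galois extensions}, Fields Inst. Commun. 43 (2004),469--515.

\bibitem[Sk]{Sk} S. Skryabin, \emph{Finiteness of the number of coideal subalgebras}, Proc. Amer. Math. Soc. 145 (2017), 2859--2869.

\bibitem[St]{St} D. \c Stefan, \emph{The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite}, J. Algebra 193 (1997), 571--580.

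\end{thebibliography}

\end{document}
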